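\documentclass[12pt]{amsart}
\usepackage{amssymb, amsfonts}

\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\renewcommand{\d}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
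\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmnonum}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Failure of the Stone--Weierstrass conjecture]{Distance to C*-subalgebras and the Failure of the General Stone--Weierstrass Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a simple unital nuclear C*-algebra $\cA$, acting on a separable Hilbert space, and a proper simple nuclear C*-subalgebra $\cB$ that contains the identity and separates the pure states of $\cA$, and even its factor states. Thus the general Stone--Weierstrass conjecture is false. No set-theoretic hypothesis beyond ZFC is used. We also show that every unital inclusion of C*-algebras can be enlarged, with no change in the distances to the subalgebra, to an inclusion in which the subalgebra separates the factor states.
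\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

Let $\cA$ be a unital C*-algebra and let $\cB$ be a C*-subalgebra containing its identity element. The distance to $\cB$,
\[
L(A) = \inf\{\|A-B\| : B \in \cB\},
\]
is a seminorm on $\cA$. Rieffel \cite{R} proved that it satisfies a strong form of the Leibniz inequality. He did this by showing that it is always computed by a commutator: for each $A$ there are a representation $\pi$ and a Hermitian unitary $U$ commuting with $\pi(\cB)$ such that
\[
L(A) = (1/2)\|[U,\pi(A)]\| .
\]
He also studied the linear functionals that certify the value of $L(A)$, which he calls witnesses, and he found that for finite-dimensional $\cB$ a witness can be assembled from finitely many pure states (section 7 of \cite{R}).

How much of this last fact survives for a general subalgebra? The least that one could ask is that pure states should notice when $L$ is not identically zero. This is the \emph{general Stone--Weierstrass conjecture}, which goes back to Kaplansky \cite{Kap}. In the unital case it says that if $\cB$ separates the pure states of $\cA$, then $\cB = \cA$.

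Kaplansky's results give the conjecture for all C*-algebras of type I. Glimm \cite{Gl} proved that $\cB = \cA$ whenever $\cB$ separates the weak-$*$ \emph{closure} of the set of pure states. Neither theorem needs separability. For separable $\cA$, the method of Sakai \cite{Sk} settles the case in which $\cB$ is nuclear. Following work of Anderson and Bunce \cite{AB}, Longo \cite{Lo} and Popa \cite{Po} proved that $\cB = \cA$ if $\cA$ is separable and $\cB$ separates the \emph{factor} states, that is, the states whose GNS representations generate factors. See also \cite{Ak}. Our main result is:

\begin{thmnonum}
There are a simple unital nuclear C*-algebra $\cA$ acting on a separable Hilbert space, a simple nuclear C*-subalgebra $\cB$ containing $1_\cA$, and a projection $C \in \cA$ with $L(C) = 1/2$, such that
\[
\pi(\cB)'' = \pi(\cA)''
\]
whenever $\pi$ is a direct sum of factor representations of $\cA$. In particular $\cB \neq \cA$, although $\cB$ separates the factor states of $\cA$, and so its pure states.
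\end{thmnonum}

Thus the general conjecture is false, and separability cannot be removed either from Sakai's theorem or from the theorem of Longo and Popa. (The preprint \cite{Tl} announces the latter theorem without separability. Our theorem is incompatible with that announcement.) Our algebras have the cardinality of the continuum and are necessarily non-separable. We do not treat the separable case of the conjecture.

The idea of the construction is as follows. The trace representation of a UHF algebra can be decomposed as a direct integral in two ways, over Cantor sets $Y_0$ and $Y_1$, so that all of the fibers are inequivalent. We let $C$ act in one way along the first decomposition and in another way along the second, while $\cB$ acts in the same way in both. This keeps $C$ away from $\cB$. But a factor representation can see only one point of $Y_0 \cup Y_1$, and at one point the uncertainty about $C$ is smaller by a factor of $1/\sqrt2$. At each point we plant a new copy of the entire construction, in such a way that the remaining uncertainty is carried by the copy of $C$. So if $\d$ is the largest distance from $C$ to $\cB$ that factor representations can detect, then $\d \leq \d/\sqrt2$.

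Several ingredients have antecedents. The two decompositions come from maximal abelian subalgebras of the kind introduced by Tauer \cite{Ta}, built here from mutually unbiased bases \cite{Iv}. The copies are planted by means of sums over the ``shells'' of a decreasing sequence of projections. Such shells, attached to a large family of pure states of a UHF algebra, are used in Tanaka's recent counterexample in ZFC to Naimark's problem \cite{Tn}. (The first counterexample to that problem, by Akemann and Weaver \cite{AW}, used Jensen's diamond principle.) The commutative prototype for blowing up every point at once is Fedorchuk's resolution of a compact space \cite{Fe}.

The construction occupies Sections \ref{trees}, \ref{proj} and \ref{algs}. In Section \ref{reps} we analyze an arbitrary representation of $\cA$, and in Section \ref{fail} we deduce that $\cB$ separates the factor states. Up to that point we need only basic facts about von Neumann algebras. Simplicity and nuclearity are proved in Section \ref{simple}. In Section \ref{hide} we return to the seminorm $L$, and use Rieffel's commutator formula to show that every seminorm of this kind can be hidden from the factor states.

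All representations are unital. For a Hilbert space $\cK$ we write $\cL(\cK)$ for the algebra of bounded operators on $\cK$. The letters $s$, $t$ and $u$ always take the values $0$ and $1$.

\section{Two trees of projections in a UHF algebra}
\label{trees}

Fix odd primes $N_1 < N_2 < \cdots$ with $N_{h+1} \geq 2N_1 \cdots N_h$ for every $h$, and set $\e_h = N_h^{-1/2}$. Let
\[
\cG_h = M_{N_1}(\bC) \otimes \cdots \otimes M_{N_h}(\bC), \qquad \cG_0 = \bC,
\]
and let $\cG$ be the UHF algebra that they generate.

By a \emph{node of type $s$ and generation $h$} we mean a tuple $\nu = (s; b_1, \dots, b_h)$ with $b_i \in \bZ/N_i\bZ$. Its \emph{children} are the nodes $(\nu, b)$ for $b \in \bZ/N\bZ$, where $N = N_{h+1}$. Counting both types, there are at most $N$ nodes of generation $h$, so we can give them distinct labels $a(\nu) \in \bZ/N\bZ$. Let $r_{(\nu,b)}$ be the projection, in the last tensor factor of $\cG_{h+1}$, onto the unit vector
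\[
N^{-1/2}\big(\exp(2\pi i(a(\nu)x^2 + bx)/N)\big)_{x \in \bZ/N\bZ} .
\]
The vectors for the children of one node form an orthonormal basis. The inner product of the vectors for children of two different nodes is a Gauss sum divided by $N$, and so it has modulus $N^{-1/2}$. Thus
\begin{equation}
\label{gauss}
\|r_\mu r_\nu\| \leq \e_h \quad \text{for distinct nodes $\mu, \nu$ of generation $h \geq 1$.}
\end{equation}

Set $q_\nu = 1$ for the two nodes of generation $0$, and $q_{(\nu,b)} = q_\nu r_{(\nu,b)}$. The $q_\nu$ of a given type and of generation $h$ are minimal projections of $\cG_h$ with sum $1$. Let $Y_s$ be the Cantor set of infinite branches through the nodes of type $s$. We identify $C(Y_s)$ with the subalgebra of $\cG$ generated by the $q_\nu$ of type $s$. For $X \in \cG_h$ let
\[
\Phi_s(X) = \sum q_\nu X q_\nu \ \in \ C(Y_s) \cap \cG_h,
\]
where the sum is over the nodes of type $s$ and generation $h$. This does not change when $h$ is increased. Whenever two types $s$ and $s'$ are under discussion we will write
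\[
X^\circ = X - \Phi_s(X) \ \text{ if } s = s', \qquad X^\circ = X \ \text{ if } s \neq s' .
\]

\begin{lemma}
\label{lemtree}
Let $h \geq 1$, and let $\mu$ and $\nu$ be nodes of types $s$ and $s'$ and of generation at least $h$. Then $\|q_\mu X^\circ q_\nu\| \leq 2\e_h\|X\|$ for all $X \in \cG_{h-1}$.
\end{lemma}

\begin{proof}
On passing to ancestors we can assume that both nodes have generation $h$. If $\mu = \nu$ then $q_\nu X^\circ q_\nu = 0$. Otherwise we use \eqref{gauss}, together with the facts that $\|X^\circ\| \leq 2\|X\|$ and that $r_\mu$ and $r_\nu$ commute with $\cG_{h-1}$.
\end{proof}

Let $\cH$ be the Hilbert space $L^2(\cG)$ for the trace on $\cG$, with $\cG$ acting by left multiplication. Let $\cH_h$ be $\cG_h$ viewed as a subspace of $\cH$. Let $q_\nu^\sharp$ be right multiplication by $q_\nu$, which is a projection commuting with $\cG$. Finally, let $e_s$ be the projection of $\cH$ onto the closure of $C(Y_s)$. It commutes with $C(Y_s)$ and fixes the vector $1$.

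\begin{lemma}
\label{lemgns}
Let $h \geq 0$.
\begin{itemize}
\item[(a)] We have $e_s \leq \sum q_\nu q_\nu^\sharp$, where the sum is over the nodes of type $s$ and generation $h$. Both sides leave $\cH_h$ invariant, and they agree there.
\item[(b)] If $\nu$ has generation $h+1$, then $\|q_\nu \xi\| \leq \e_{h+1}\|\xi\|$ for all $\xi \in \cH_h$. In particular, along any branch the projections $q_\nu$ decrease strongly to $0$ on $\cH$.
\end{itemize}
\end{lemma}

\begin{proof}
The sum in (a) is a projection that fixes each vector of $C(Y_s)$. It carries $X \in \cH_h$ to $\Phi_s(X)$, which lies both in $\cH_h$ and in the range of $e_s$. This gives (a). Part (b) holds because the trace is a product state and takes the value $1/N_{h+1}$ on $r_\nu$.
\end{proof}

\section{A projection that contains copies of itself}
\label{proj}

List the nodes of positive generation, of both types, in a single sequence in order of non-decreasing generation. From now on we refer to these nodes by their positions $n = 1, 2, \dots$ in the list. We write $s(n)$ and $g(n)$ for the type and the generation of the node $n$, and $q_n$ and $r_n$ for its projections. Let $n_h$ be the first node of generation $h+1$, so that $g(n) \leq h$ exactly when $n < n_h$.

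We define finite-dimensional Hilbert spaces $\cK_h$ and $\cV_n$ recursively by
\[
\cK_h = \cH_h \otimes \bC^2 \otimes \bigotimes_{n < n_h} \cV_n, \qquad \cV_n = \cK_{g(n)-1} .
\]
Each has a distinguished unit vector, its \emph{vacuum}. That of $\cK_h$ is the tensor product of $1 \in \cH_h$, of $(1,0) \in \bC^2$, and of the vacua of the $\cV_n$. Using the vacua as reference vectors we form the separable Hilbert space
\[
\cK = \cH \otimes \bC^2 \otimes \bigotimes_{n \geq 1} \cV_n ,
\]
with vacuum $\Omega$. The $\cK_h$ are an increasing sequence of subspaces of $\cK$ with dense union. Let $P_h$ be the projection onto $\cK_h$, and let $E_n \in \cL(\cV_n)$ be the projection onto the vacuum of $\cV_n$. Operators on a tensor factor will be regarded as operators on $\cK$. Set
\[
\cD_n = M_2(\bC) \otimes \bigotimes_{m < n} \cL(\cV_m), \qquad \cU_h = \cG_h \otimes \cD_{n_h} .
\]
Let $\cD$ and $\cU = \cG \otimes \cD$ be the UHF algebras that these generate. Note that $P_h$ commutes with $\cU_h$.

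We will work in the algebra
\[
\cW = \cL(\cK) \oplus \cL(\cK),
\]
whose elements we write as $A = (A^0, A^1)$. We identify $\cL(\cK)$ with the \emph{diagonal} of $\cW$, consisting of the elements for which $A^0 = A^1$.

Suppose for the moment that for each $n$ we are given two projections $C_n^0$ and $C_n^1$ in $\cL(\cV_n)$ such that $C_n^u E_n = uE_n$. Define projections in $C(Y_s) \otimes \cL(\cV_n)$ by
\[
G^u_{s,n} = uE_n + \d_{s,s(n)}\, q_n (C_n^u - uE_n) .
\]
They satisfy
\begin{equation}
\label{gprop}
G^u_{s,n}E_n = uE_n, \qquad G^u_{s,n}(1-E_n) \leq \d_{s,s(n)}\, q_n, \qquad G^u_{s(n),n}\, q_n = C_n^u q_n .
\end{equation}
We want projections $F_{s,n} \in \cW$ such that
\begin{equation}
\label{rec}
F_{s,n} = G^0_{s,n}(1 - F_{s,n+1}) + G^1_{s,n} F_{s,n+1} .
\end{equation}
To obtain them, consider the subspace of $\cK$ fixed by all the $E_n$ with $n \geq m$. On this subspace set $F^t_{s,n} = \d_{s,t}\, e_s$ for $n \geq m$, and define $F^t_{s,n}$ for $n < m$ by downward recursion from \eqref{rec}. Inductively, $F^t_{s,n+1}$ is a projection commuting with $C(Y_s)$ and $\cD_{n+1}$, and so with the $G^u_{s,n}$. It follows that $F^t_{s,n}$ is a projection commuting with $C(Y_s)$ and $\cD_n$. It also commutes with every $E_l$. By the first relation in \eqref{gprop} the definitions for different $m$ are consistent, and so they define projections on all of $\cK$ with these properties.

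For $m \geq n$ set $W_{n,m} = E_n \cdots E_{m-1}(1 - E_m)$, and set $W_{n,\infty} = \prod_{m \geq n} E_m$. For fixed $n$ these projections have sum $1$. Since $F_{s,n}W_{n,m} = F_{s,m}W_{n,m}$, we see from \eqref{gprop} that
\begin{equation}
\label{dom}
F^t_{s,n} \ \leq \sum_{m \geq n,\ s(m) = s} W_{n,m}\, q_m \ + \ \d_{s,t}\, W_{n,\infty}\, e_s .
\end{equation}
In particular, $F_{0,n}F_{1,n} = 0$.

In the factor $M_2(\bC)$ of $\cD$ consider the projections
\[
R_0 = \begin{pmatrix} 0 & 0 \\ 0 & 1 \end{pmatrix}, \qquad
R_1 = \begin{pmatrix} 1 & 0 \\ 0 & 0 \end{pmatrix}, \qquad
R = \frac12 \begin{pmatrix} 1 & 1 \\ 1 & 1 \end{pmatrix} .
\]
What matters about them is that $\|R_s - R\| = 1/\sqrt2$. Set
\begin{equation}
\label{defC}
C = R + (R_0 - R)F_{0,1} + (R_1 - R)F_{1,1} .
\end{equation}
This is a projection in $\cW$, because $F_{0,1}$ and $F_{1,1}$ are orthogonal projections commuting with $M_2(\bC)$. Since $F^t_{s,1}\Omega = \d_{s,t}\Omega$, we have
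\begin{equation}
\label{vac}
C^0\Omega = 0, \qquad C^1\Omega = \Omega .
\end{equation}

On $\cK_h$ we have $F^t_{s,n} = \d_{s,t}\, e_s$ for $n \geq n_h$, while $G^u_{s,n} \in \cU_h$ for $n < n_h$. By Lemma \ref{lemgns}(a) it follows that every $F_{s,n}$, and so also $C$, commutes with $P_h$. It also follows that the restriction of $C^t$ to $\cK_h$ depends only on the $C_n^u$ with $g(n) \leq h$. We can therefore choose the $C_n^u$, by recursion on the generation, as follows:
\[
\text{$C_n^t$ is the restriction of $C^t$ to $\cK_{g(n)-1}$, viewed as acting on $\cV_n$.}
\]
The requirement that $C_n^tE_n = tE_n$ holds by \eqref{vac}. We fix this choice from now on.

We need one more piece of notation. For $n \leq m$ let $J^u_{s,n,m}$ be obtained by running the recursion \eqref{rec} down from $m$ to $n$ with the scalar $u$ in place of $F_{s,m}$. This is a projection in the algebra generated by the $G^0_{s,l}$ and $G^1_{s,l}$ for $n \leq l < m$. Since \eqref{rec} is affine in $F_{s,n+1}$, we have
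\begin{equation}
\label{outer}
F_{s,n} = J^0_{s,n,m} + (J^1_{s,n,m} - J^0_{s,n,m})F_{s,m} .
\end{equation}

\section{The algebras $\cA$ and $\cB$}
\label{algs}

Let $\cC_s$ be the C*-algebra generated by $C(Y_s)$, by $\cD$, and by the $F_{s,n}$ for all $n$. Then $C(Y_s)$ is central in $\cC_s$. Let $\cF_h$ be the C*-algebra generated by $\cU_h$, $F_{0,n_h}$ and $F_{1,n_h}$. It contains $F_{s,n}$ for all $n \leq n_h$, so the $\cF_h$ increase with $h$. Also, $P_h$ commutes with $\cF_h$.

Let $y \in Y_s$. For $k \geq 1$ let $y(k)$ be the node of generation $k$ on the branch $y$, and let
\[
S_{y,k} = q_{y(k)} - q_{y(k+1)} .
\]
By Lemma \ref{lemgns}(b) we have $\sum_{l \geq k} S_{y,l} = q_{y(k)}$ strongly on $\cK$.

\begin{definition}
A \emph{shell sum at} $y \in Y_s$ is a strongly convergent sum $\sum_k S_{y,k}X_k$ in $\cW$, where $\{X_k\}$ is a bounded sequence with $X_k \in \cC_s \cap \cF_k$.
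\end{definition}

A shell sum $X$ at $y$ commutes with $C(Y_s)$, and $X(1 - q_{y(k)}) \in \cC_s$ for every $k$. We will use two kinds of shell sums. The first are the diagonal projections
\[
J^u_{y,n} = \sum_{k :\, y(k) \geq n} S_{y,k}\, J^u_{s,n,y(k)} .
\]
For the second kind, let $A \in \cW$, and let $A^t_n \in \cL(\cV_n)$ be the compression of $A^t$ to $\cK_{g(n)-1}$. This agrees with our notation $C^t_n$. Set
\[
\Lambda_y(A) = \sum_k S_{y,k}\big( A^0_{y(k)}(1 - F_{s,y(k)+1}) + A^1_{y(k)}F_{s,y(k)+1} \big) .
\]
The map $\Lambda_y$ is linear, contractive and $*$-preserving. If $A$ is diagonal then the $F$'s drop out, and $\Lambda_y(A)$ is diagonal. We think of $\Lambda_y(A)$ as a copy of $A$ planted at $y$.

For a unital C*-subalgebra $\cE$ of $\cW$, let $\Gamma_0(\cE)$ be the C*-algebra generated by $\cU$, by all the $J^u_{y,n}$, and by all the sets $\Lambda_y(\cE)$, where $y$ ranges over $Y_0 \cup Y_1$. Let $\Gamma(\cE)$ be generated by $\Gamma_0(\cE)$ and all the $F_{s,n}$.

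\begin{definition}
Let $\cA_0$ be the span of $1$ and $C$, let $\cB_0 = \bC 1$, and set
\[
\cA_{j+1} = \Gamma(\cA_j), \qquad \cB_{j+1} = \Gamma_0(\cB_j) .
\]
Both sequences are increasing. We let $\cA$ and $\cB$ be the closures of their unions.
\end{definition}

Thus $\cB \subseteq \cA$, and $\cA = \Gamma(\cA)$ and $\cB = \Gamma_0(\cB)$. Every $B \in \cB$ is diagonal, so by \eqref{vac} we have $\|C - B\| \geq |t - \<B\Omega, \Omega\>|$ for both values of $t$. Since $\|C - 1/2\| = 1/2$, we obtain:

\begin{proposition}
\label{proper}
The distance from $C$ to $\cB$ is $1/2$.
\end{proposition}

We next show that shell sums can be truncated with little loss.

\begin{lemma}
\label{trunc}
Let $A$ be a $*$-polynomial in elements of $\bigcup \cF_h$ and in shell sums at the points $y_1, \dots, y_p$. Then there are a constant $\kappa$ and, for all large $h$, elements $A^{(h)} \in \cF_h$, such that
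\[
\|(A - A^{(h)})P\| \leq \kappa\, \e_{h+1}
\]
for every projection $P \in \cW$ that commutes with $\cF_h$ and satisfies $\|q_{y_i(h+1)}P\| \leq \e_{h+1}$ for all $i$.
\end{lemma}

\begin{proof}
For a shell sum $X = \sum S_{y,k}X_k$ set
\[
X^{(h)} = \sum_{k < h} S_{y,k}X_k + q_{y(h)}X_h \ \in \ \cF_h .
\]
These elements are uniformly bounded, and $X - X^{(h)} = (X - X^{(h)})q_{y(h+1)}$. This proves the lemma for $X$. Let $A^{(h)}$ be obtained from $A$ by replacing each shell sum $X$ by $X^{(h)}$. In a product we can make the replacements one at a time, starting from the right, because $P$ commutes with the factors that have already been replaced.
\end{proof}

By Lemma \ref{lemgns}(b) we can take $P = P_h$. On doing this for both $A$ and $A^*$, and then taking norm limits, we find that
\begin{equation}
\label{qd}
\|[P_h, A]\| \to 0 \quad \text{for every } A \in \cA .
\end{equation}

\begin{proposition}
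\label{germ}
Let $y \in Y_s$ and let $A, A' \in \cA$.
\begin{itemize}
\item[(a)] $\|(\Lambda_y(AA') - \Lambda_y(A)\Lambda_y(A'))q_{y(k)}\| \to 0$ as $k \to \infty$.
\item[(b)] $\Lambda_y(A)$ commutes with every $J^u_{y,n}$. If $y(k) \geq n$, then $\Lambda_y(A)q_{y(k)}$ commutes with $\cD_n$.
\item[(c)] If $y(k) \geq n$, then
\[
F_{s,n}\, q_{y(k)} = \big(J^0_{y,n} + (J^1_{y,n} - J^0_{y,n})\Lambda_y(C)\big) q_{y(k)} .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) follows from \eqref{qd}, since $F_{s,y(k)+1}$ is a projection commuting with $\cL(\cV_{y(k)})$. For (b), note that the $k$-th term of $\Lambda_y(A)$ commutes with $C(Y_s) \otimes \cD_{y(k)}$, and that this algebra contains $J^u_{s,n,y(k)}$. For (c), the last relation in \eqref{gprop}, together with \eqref{rec}, shows that
\[
\Lambda_y(C) = \sum_l S_{y,l}\, F_{s,y(l)} .
\]
Now multiply \eqref{outer}, for $m = y(l)$, by $S_{y,l}$, and sum over $l \geq k$.
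\end{proof}

\section{The representations of $\cA$}
\label{reps}

In this section $\cE$ is a unital C*-subalgebra of $\cA$ containing $C$, and $\pi$ is any representation of $\Gamma(\cE)$, on a Hilbert space $\cH_\pi$. The main case is that in which $\cE = \Gamma(\cE) = \cA$. The cases $\cE = \cA_j$ will be used for nuclearity.

Let $\cM = \pi(\Gamma(\cE))''$. Let $\cM_s$ be the von Neumann algebra generated by the images of $\cC_s$, and of the $J^u_{y,n}$ and $\Lambda_y(\cE)$ for $y \in Y_s$. Let $\cN_s = \pi(C(Y_s) \otimes \cD)''$. Note that $\pi(C(Y_s))$ is central in $\cM_s$.

The sums that define our generators need not converge to those generators in the representation $\pi$. We isolate the discrepancy by means of two kinds of self-adjoint operators in $\cM_s$, which we call the \emph{singular operators of type $s$}. The first are the projections
\[
Q_y = \lim_k \pi(q_{y(k)}), \qquad y \in Y_s .
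\]
The second are the weak limits
\[
T_{s,n} = \lim_m \pi(F_{s,n} - J^0_{s,n,m}),
\]
taken along a free ultrafilter that is fixed once and for all. Thus
\begin{equation}
\label{regF}
\pi(F_{s,n}) - T_{s,n} \in \cN_s .
\end{equation}
Similarly, if $X$ is one of our generating shell sums at $y \in Y_s$, then
\begin{equation}
\label{regX}
\pi(X)(1 - Q_y) = \lim_k \pi(X(1 - q_{y(k)})) \in \pi(\cC_s)'' .
\end{equation}
Let $Z_s \in \cM_s$ be the projection onto the closed span of the vectors $\pi(D)T\xi$, where $D \in \cD$, $\xi \in \cH_\pi$, and $T$ is singular of type $s$. It commutes with $\cN_s$.

\begin{proposition}
\label{struct}
With notation as above:
\begin{itemize}
\item[(a)] $Z_s$ is central in $\cM_s$, and $(1 - Z_s)\cM_s = (1 - Z_s)\cN_s$. Furthermore, $\cM$ is generated by $\pi(\cU)$, $Z_0\cM_0$ and $Z_1\cM_1$.
\item[(b)] $Z_0\cM Z_1 = 0$ and $Z_s\cM Z_s = Z_s\cM_s$.
\item[(c)] Let $y \in Y_s$ with $Q_y \neq 0$. Then
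\[
\pi_y(A) = \pi(\Lambda_y(A))Q_y
\]
defines a representation of $\cE$ on $Q_y\cH_\pi$. Let $\cO_y$ be the C*-algebra generated by $\pi(\cD)Q_y$ and all the $\pi(J^u_{y,n})Q_y$. Then $\cO_y$ commutes with $\pi_y(\cE)$, and together they generate $Q_y\cM_s$.
\end{itemize}
\end{proposition}

The proposition rests on the following lemma, which says that $\cG$ cannot move one singular part to another except through $C(Y_s)$.

\begin{lemma}
\label{key}
For every $X \in \bigcup \cG_h$ we have
\[
Z_s\, \pi(X)\, Z_{s'} = \d_{s,s'}\, \pi(\Phi_s(X))Z_s .
\]
\end{lemma}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition \ref{struct}]
(a) Consider the von Neumann algebra
\[
(1 - Z_s)\cN_s \oplus Z_s\cM_sZ_s .
\]
It contains $\cN_s$ and the singular operators of type $s$. By \eqref{regF} it contains $\pi(\cC_s)$. If $X$ is a generating shell sum at $y \in Y_s$, it contains $\pi(X)(1-Q_y)$ by \eqref{regX}, and it contains $\pi(X)Q_y$ because $Q_y$ is central in $\cM_s$ and $Q_y \leq Z_s$. So it is all of $\cM_s$. The last assertion of (a) follows, since $\cM_s = \cN_s + Z_s\cM_s$ and $\cN_s \subseteq \pi(\cU)''$.

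(b) By (a), a weakly dense subalgebra of $\cM$ is spanned by products
\[
V = V_0M_1V_1 \cdots M_pV_p ,
\]
where $M_i \in Z_{s_i}\cM_{s_i}$ and each $V_i$ has the form $\pi(XD)$ with $X \in \bigcup\cG_h$ and $D \in \cD$. In $Z_sVZ_{s'}$ each $V_i$ stands between two of the projections $Z_0, Z_1$, and these commute with $\pi(\cD)$. By Lemma \ref{key} the product is $0$ unless all of the types agree, and in that case it lies in $Z_s\cM_s$.

(c) Since $\Lambda_y(1) = q_{y(1)}$, Proposition \ref{germ}(a) shows that $\pi_y$ is a representation. Proposition \ref{germ}(b) shows that it commutes with $\cO_y$. We examine the generators of $\cM_s$ on $Q_y\cH_\pi$. The algebra $C(Y_s)$ acts by scalars. By Proposition \ref{germ}(c),
\begin{equation}
\label{atom}
\pi(F_{s,n})Q_y = \pi(J^0_{y,n})Q_y + \pi(J^1_{y,n} - J^0_{y,n})\,\pi_y(C) .
\end{equation}
Thus $\pi(\cC_s)Q_y$ lies in the algebra generated by $\cO_y$ and $\pi_y(\cE)$. The generating shell sums at $y$ give elements of this algebra by definition. Those at the other points of $Y_s$ give elements of $\pi(\cC_s)''Q_y$, by \eqref{regX}.
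\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Let us say that a projection is \emph{$h$-thin of type $s$} if it is either $q_m$ with $s(m) = s$, or $F_{s,m}$, where in both cases $g(m) \geq h$. We claim that if $P$ and $P'$ are $h$-thin of types $s$ and $s'$, then
\begin{equation}
\label{thin}
\|PX^\circ P'\| \leq 2\e_h\|X\| \quad \text{for all } X \in \cG_{h-1} .
\end{equation}
To see this, fix a component $t$ of $\cW$. The projections $E_n$, together with the $q_\nu^\sharp$ for the nodes $\nu$ of type $t$, generate a commutative von Neumann algebra on $\cK$ that commutes with $\cG$. By \eqref{dom} and Lemma \ref{lemgns}(a), $P^t$ is dominated by a projection of the form $\sum_i W_i\, q_{\mu_i}$, where the $W_i$ are mutually orthogonal projections in this commutative algebra and the $\mu_i$ are nodes of type $s$ and generation at least $h$. In the same way $(P')^t \leq \sum_j W'_j\, q_{\nu_j}$. Now
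\[
\Big(\sum_i W_i\, q_{\mu_i}\Big) X^\circ \Big(\sum_j W'_j\, q_{\nu_j}\Big) = \sum_{i,j} W_iW'_j\, q_{\mu_i}X^\circ q_{\nu_j}
\]
is an orthogonal direct sum. So \eqref{thin} follows from Lemma \ref{lemtree}.

By \eqref{outer}, $F_{s,n} - J^0_{s,n,m}$ is a self-adjoint contraction supported under $F_{s,m}$. Thus each singular operator of type $s$ is a weak limit of images of self-adjoint contractions that are supported under $h$-thin projections of type $s$, with $h \to \infty$. These thin projections eventually commute with any given $D \in \bigcup \cD_n$. Let $T$ and $T'$ be singular of types $s$ and $s'$. On using \eqref{thin} and taking the two weak limits one after the other, we obtain
\[
T\, \pi(X^\circ D)\, T' = 0 .
\]
By continuity this holds for all $D \in \cD$. Since $\cD$ commutes with $\cG$, it follows that $Z_s\pi(X^\circ)Z_{s'} = 0$. As $Z_s$ commutes with $\pi(\Phi_s(X))$, this is the desired formula.
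\end{proof}

We remark that all of this applies also to a representation of $\Gamma_0(\cE)$ when $\cE$ is a unital C*-subalgebra of $\cB$. One simply omits the $F_{s,n}$ and the $T_{s,n}$, and replaces $\cC_s$ by $C(Y_s) \otimes \cD$. The projection $C$ was needed only for \eqref{atom}.

\section{The failure of the Stone--Weierstrass conjecture}
\label{fail}

We now take $\cE = \cA$. In a general representation the singular part can be spread diffusely over $Y_s$. In a factor representation it cannot.

\begin{proposition}
\label{factor}
Let $\pi$ be a direct sum of factor representations of $\cA$. Then
\[
Z_s = \sum_{y \in Y_s} Q_y ,
\]
and whenever $Q_y \neq 0$ the representation $\pi_y$ is again a direct sum of factor representations of $\cA$.
\end{proposition}

\begin{proof}
The singular operators, the $Z_s$ and the $\pi_y$ can all be computed summand by summand. So we can assume that $\cM$ is a factor, and that $Z_s \neq 0$. By Proposition \ref{struct}(b), $Z_s\cM_s$ is a corner of $\cM$, and so it is a factor. Its center contains $\pi(C(Y_s))Z_s$. Thus $C(Y_s)$ acts on the range of $Z_s$ by evaluation at some point $y$. Consequently $Z_s = Q_y$, and $Q_{y'} = 0$ for the other points $y'$ of $Y_s$. By Proposition \ref{struct}(c), the center of $\pi_y(\cA)''$ commutes with a generating set of the factor $Q_y\cM_s$. So this center is trivial.
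\end{proof}

\begin{theorem}
\label{main}
If $\pi$ is a direct sum of factor representations of $\cA$, then $\pi(\cB)'' = \pi(\cA)''$.
\end{theorem}

\begin{proof}
For $A \in \cA$ let
\[
\d(A) = \sup_\pi\, \dist(\pi(A), \pi(\cB)'') \ \leq \ \|A\| ,
\]
where $\pi$ ranges over all direct sums of factor representations of $\cA$. The elements $A$ with $\d(A) = 0$ form a C*-subalgebra containing $\cB$. We must show that it is $\cA$.

Fix such a $\pi$. All of the $Q_y$ are in $\pi(\cB)''$, and so by Proposition \ref{factor} the $Z_s$ are too. The $Q_y$, for $y \in Y_0 \cup Y_1$, are mutually orthogonal, since $Z_0Z_1 = 0$. For each $y$ with $Q_y \neq 0$, Proposition \ref{factor} and weak compactness provide an element
\[
B_y \in \pi_y(\cB)'' \subseteq Q_y\, \pi(\cB)''\, Q_y \qquad \text{with} \qquad \|\pi_y(C) - B_y\| \leq \d(C) .
\]
By Proposition \ref{struct}(a) we have $\pi(F_{s,n})(1 - Z_s) \in \pi(\cB)''$. Together with \eqref{atom} this shows that, modulo $\pi(\cB)''$,
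\begin{equation}
\label{modF}
\pi(F_{s,n}) \ \equiv \ \sum_{y \in Y_s} \pi(J^1_{y,n} - J^0_{y,n})\,(\pi_y(C) - B_y) .
\end{equation}
Then by \eqref{defC},
\[
\pi(C) \ \equiv \ \sum_{s}\ \sum_{y \in Y_s} \pi(R_s - R)\, \pi(J^1_{y,1} - J^0_{y,1})\,(\pi_y(C) - B_y) .
\]
The term for $y$ is supported on $Q_y$ on both sides. Its norm is at most $\d(C)/\sqrt2$, because a difference of two projections has norm at most $1$. So the whole sum has norm at most $\d(C)/\sqrt2$. Since $\pi$ was arbitrary,
\[
\d(C) \leq \d(C)/\sqrt2 ,
\]
and therefore $\d(C) = 0$.

From \eqref{modF} we now see that $\d(F_{s,n}) = 0$, so that $\d$ vanishes on $\cC_0$ and $\cC_1$. Suppose that $\d(A) = 0$, and let $y \in Y_s$. Then
\[
\pi(\Lambda_y(A)) = \pi(\Lambda_y(A))(1 - Q_y) + \pi_y(A),
\]
where the last term is absent if $Q_y = 0$. The first term is in $\pi(\cC_s)''$ by \eqref{regX}, and the second is in $\pi_y(\cB)''$ by Proposition \ref{factor}. Both are therefore in $\pi(\cB)''$, and so $\d(\Lambda_y(A)) = 0$. By induction $\d$ vanishes on every $\cA_j$, and so on $\cA$.
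\end{proof}

\begin{corollary}
\label{separate}
The proper C*-subalgebra $\cB$ separates the factor states of $\cA$, and in particular its pure states.
\end{corollary}

\begin{proof}
It is proper by Proposition \ref{proper}. Two factor states are vector states for the direct sum $\pi$ of their GNS representations. If they agree on $\cB$, then these vector states agree on $\pi(\cB)'' = \pi(\cA)''$.
\end{proof}

We remark that non-separability enters at just one place. In Proposition \ref{factor} we have no control over which point $y$ occurs, and so a copy must be planted at every point of $Y_0 \cup Y_1$.

\section{The algebras are simple and nuclear}
\label{simple}

To prove simplicity we show that the norm of an element of $\cA$ can be computed on projections of $\cU$ on which that element is close to an element of $\cU$.

\begin{theorem}
\label{thmsimple}
The C*-algebras $\cA$ and $\cB$ are simple.
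\end{theorem}

\begin{proof}
Let $h \geq 1$. The space $\cK_h$ contains a unit vector $v$ that is fixed by both $C^0$ and $C^1$. Indeed, $\cH_1$ has dimension $N_1^2 > 2N_1$, and so it contains a unit vector killed by both $e_0$ and $e_1$. We obtain $v$ by tensoring this vector with a unit vector in the range of $R$ and with vacua. Since $C^0\Omega = 0$, the vector $v$ is orthogonal to the vacuum.

Fix $t$. Let $\mu$ be a node of type $t$ and generation $h$, and let $n$ be a child of $\mu$, so that $\cV_n = \cK_h$. Let $E_v \in \cL(\cV_n)$ be the projection onto $v$, and set
\[
\Pi = r_n\, E_{n_h} \cdots E_{n-1}\, E_v .
\]
This is a non-zero projection of $\cU$ commuting with $\cU_h$. We have $G^u_{s,n}E_v = \d_{s,t}\, q_nE_v$ for both values of $u$, and $q_n = q_\mu r_n$. So by \eqref{rec},
\[
F_{s,n_h}\Pi = \d_{s,t}\, q_\mu \Pi .
\]
Thus $\Pi$ commutes with $\cF_h$. Furthermore, $X\Pi = \Theta_\mu(X)\Pi$ for $X \in \cF_h$, where $\Theta_\mu$ is the homomorphism from $\cF_h$ to the matrix algebra $\cU_h$ that fixes $\cU_h$ and sends $F_{s,n_h}$ to $\d_{s,t}\, q_\mu$. On the other hand, Lemma \ref{lemgns}(a) gives
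\[
X^tP_h = \sum_\mu \Theta_\mu(X)\, q_\mu^\sharp P_h \qquad \text{for } X \in \cF_h,
\]
as one checks on the generators. Here the sum is over the nodes of type $t$ and generation $h$. Consequently
\begin{equation}
\label{fiber}
\|X^tP_h\| \leq \max_\mu \|\Theta_\mu(X)\| .
\end{equation}

Now let $\pi$ be a non-zero representation of $\cA$. It is isometric on the simple algebra $\cU$. Let $A \in \cA$ be a polynomial as in Lemma \ref{trunc}, and let $h$ be so large that $A^{(h)}$ is defined and $N_{h+1} > p$. For each $\mu$ we can choose the child $n$ to be different from all of the $y_i(h+1)$. Then $\|q_{y_i(h+1)}\Pi\| \leq \e_{h+1}$ by \eqref{gauss}, so Lemma \ref{trunc} applies to $\Pi$. Since $\Theta_\mu(A^{(h)})\Pi \in \cU$, we obtain
\[
\|\pi(A)\| \ \geq \ \|\pi(A\Pi)\| \ \geq \ \|\Theta_\mu(A^{(h)})\| - \kappa\,\e_{h+1} .
\]
By \eqref{fiber}, and by Lemma \ref{trunc} for $P_h$, it follows that
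\[
\|\pi(A)\| \geq \|A^tP_h\| - 2\kappa\,\e_{h+1} .
\]
On letting $h \to \infty$ we get $\|\pi(A)\| \geq \|A^t\|$, for each $t$. Such polynomials are dense in $\cA$, and so $\pi$ is isometric. The same argument applies to $\cB$, because $\cB$ contains $\cU$.
\end{proof}

For nuclearity we use the theorem of Choi and Effros \cite{CE} that a C*-algebra is nuclear exactly if all of its representations generate injective von Neumann algebras. We also use the standard permanence properties, for which see chapter IV of \cite{Bl}. Nuclearity passes to quotients, tensor products and inductive limits. Injectivity passes to direct sums and direct summands, and a von Neumann algebra is injective if it has an injective corner whose central support is $1$.

\begin{theorem}
\label{thmnuc}
The C*-algebras $\cA$ and $\cB$ are nuclear.
\end{theorem}

\begin{proof}
It suffices to show that $\Gamma(\cE)$ is nuclear whenever $\cE$ is a nuclear unital C*-subalgebra of $\cA$ containing $C$. For then each $\cA_j$ is nuclear, and so $\cA$ is also. Let $\pi$ be a representation of $\Gamma(\cE)$. We use the notation of Section \ref{reps}.

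By \eqref{rec}, $\cC_s$ is the closure of the increasing union of the algebras generated by $\cD_n$, $C(Y_s)$ and $F_{s,n}$. Each of these is the tensor product of a matrix algebra and a commutative algebra. So $\cC_s$ is nuclear.

Next let $y \in Y_s$ with $Q_y \neq 0$. Let $\cO_{y,n}$ be generated by $\pi(\cD_n)Q_y$ and the two projections $\pi(J^u_{y,n})Q_y$. These projections commute with $\pi(\cD_n)$, and two projections generate a C*-algebra of type I. So $\cO_{y,n}$ is nuclear. For $y(k) > n$ we have
\[
J^u_{y,n}\, q_{y(k)} = \big(G^0_{s,n}(1 - J^u_{y,n+1}) + G^1_{s,n}J^u_{y,n+1}\big) q_{y(k)} ,
\]
and $\pi(G^u_{s,n})Q_y \in \pi(\cD_{n+1})Q_y$. Thus the $\cO_{y,n}$ increase with $n$, and so $\cO_y$ is nuclear. By Proposition \ref{struct}(c), $Q_y\cM_s$ is generated by a representation of the nuclear algebra $\cO_y \otimes \cE$, and so it is injective.

By \eqref{regX}, $\cM_s$ is the direct sum of the algebras $Q_y\cM_s$ and of $(1 - \sum_y Q_y)\pi(\cC_s)''$. So $\cM_s$ is injective. By Proposition \ref{struct}(b), the corner of $\cM$ given by $Z_0 + Z_1$ is $Z_0\cM_0 \oplus Z_1\cM_1$, and so it is injective. Let $Z$ be the central support of $Z_0 + Z_1$ in $\cM$. Then $Z\cM$ is injective. By Proposition \ref{struct}(a) we have $(1 - Z)\cM = (1-Z)\pi(\cU)''$, which is also injective. Thus $\cM$ is injective, as needed.

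In view of the remark at the end of Section \ref{reps}, the same proof shows that each $\cB_j$ is nuclear.
\end{proof}

The theorem stated in the introduction now follows from Proposition \ref{proper}, Corollary \ref{separate}, and Theorems \ref{main}, \ref{thmsimple} and \ref{thmnuc}. We remark that by \eqref{qd} the algebra $\cA$ is also quasidiagonal.

\section{Every distance seminorm can be hidden}
\label{hide}

Theorem \ref{main} says that the commutator formula for $L$ cannot be realized, even approximately, by factor representations. If $\pi$ is a direct sum of factor representations of $\cA$ and $U$ commutes with $\pi(\cB)$, then $[U, \pi(A)] = 0$ for all $A$. For the same reason, no non-zero functional that annihilates $\cB$ is a norm-convergent linear combination of factor states. This is in sharp contrast with the witnesses that exist when the subalgebra is finite-dimensional.

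We now show that this behavior places no restriction at all on the seminorm. For this we use corollary 3.4 of \cite{R}. It says that for any unital inclusion $\cB_* \subseteq \cA_*$ of C*-algebras there are a single representation $\rho$ of $\cA_*$ and a Hermitian unitary $U$ commuting with $\rho(\cB_*)$, such that
\[
\dist(X, \cB_*) = (1/2)\|[U, \rho(X)]\| \quad \text{for all } X \in \cA_* .
\]

\begin{theorem}
\label{universal}
Let $\cB_* \subseteq \cA_*$ be any unital inclusion of C*-algebras. Then there are a unital inclusion $\tilde\cB \subseteq \tilde\cA$ and an injective unital $*$-homomorphism $\iota$ from $\cA_*$ into $\tilde\cA$, such that $\tilde\cB$ separates the factor states of $\tilde\cA$, while
\[
\dist(\iota(X), \tilde\cB) = \dist(X, \cB_*) \quad \text{for all } X \in \cA_* .
\]
\end{theorem}

\begin{proof}
Let $\rho$ and $U$ be as above. By adding a direct summand on which $U = 1$ we can arrange that $\rho$ is faithful. Let $\cP$ be the C*-algebra generated by $\rho(\cA_*)$ and $U$. Using minimal tensor products, set $\tilde\cA = \cP \otimes \cA$ and $\tilde\cB = \cP \otimes \cB$. Set
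\[
\iota(X) = \rho(X) \otimes (1 - C) + U\rho(X)U \otimes C .
\]
This is an injective unital $*$-homomorphism. Let $\Delta = U\rho(X)U - \rho(X)$, so that $\|\Delta\| = 2\dist(X, \cB_*)$. Then $\iota(X)$ differs from $\Delta \otimes (C - 1/2)$ by an element of $\tilde\cB$, and so $\dist(\iota(X), \tilde\cB) \leq \|\Delta\|/2$. For the opposite inequality, let $\omega_t(A) = \<A^t\Omega, \Omega\>$. The two slice maps $\mathrm{id} \otimes \omega_t$ are contractions that agree on $\tilde\cB$, and by \eqref{vac} their values at $\iota(X)$ differ by $\Delta$. So $\dist(\iota(X), \tilde\cB) \geq \|\Delta\|/2$.

Finally, a factor representation of $\cP \otimes \cA$ restricts to a factor representation of $1 \otimes \cA$, because $1 \otimes \cA$ commutes with $\cP \otimes 1$. So if $\pi$ is a direct sum of factor representations of $\tilde\cA$, then $\pi(1 \otimes \cA) \subseteq \pi(1 \otimes \cB)''$ by Theorem \ref{main}. Thus $\pi(\tilde\cB)'' = \pi(\tilde\cA)''$, and we conclude as in Corollary \ref{separate}.
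\end{proof}

Our construction uses continuum many generators. It would be interesting to know how small the density character of a counterexample can be when the continuum hypothesis fails, and whether $\cA$ and $\cB$ can be chosen to be inductive limits of finite-dimensional C*-algebras.

\end{document}
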